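\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Critical exponents for beam and Schr\"odinger equations]
{Critical Exponents for the Beam Equation with Potentials and for the Schr\"odinger Equation without Gauge Invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the critical power for small-data global existence for
\[
\partial_t^2u+(\Delta^2+V)u=|u|^p,\qquad
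\partial_t^2u+(\Delta^2+V)u=|\partial_tu|^p,\qquad
\partial_tu-i\Delta u=|u|^p .
\]
Here $V$ is zero, or a decaying potential whose wave operator is unitary and $L^q$-bounded. For the first equation in dimension $n\ge5$, the critical power is the positive root of $np^2-(n+6)p-2$. For the other two, in every dimension, it is the positive root of $np^2-(n+2)p-2$. These numbers are strictly larger than the Fujita-type exponents. Below them, all sufficiently small multiples of any nonzero Schwartz datum blow up in finite time.

\emph{At the critical power}, data of size $\e$ live at least until time $\exp(c\e^{-p(p-1)})$. When $V=0$ we prove blow-up, with a matching upper bound, for $5\le n\le9$ in the first case and $n\le5$ in the other two. In particular, small solutions of $i\partial_tu+\Delta u=|u|^2$ on $\R^3$ blow up, and their lifespan satisfies $\log T_\e\sim\e^{-2}$.
\end{abstract}

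\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $H=\Delta^2+V$ on $\R^n$, with $V$ real and decaying, and let $p>1$. We study small real solutions of the beam (or plate) equations
\begin{align}
\partial_t^2u+Hu&=|u|^p,& (u,\partial_tu)|_{t=0}&=\e(f,g),\label{B1}\\
\partial_t^2u+Hu&=|\partial_tu|^p,& (u,\partial_tu)|_{t=0}&=\e(f,g).\label{B0}
\end{align}
The free beam operator is the product $(\partial_t+i\Delta)(\partial_t-i\Delta)$, and our arguments apply equally to complex solutions of
\begin{equation}\label{S}
\partial_tu-i\Delta u=|u|^p,\qquad u|_{t=0}=\e f.
\end{equation}
For any $\kappa\in\mathbb C\setminus\{0\}$, the equation $i\partial_tu+\Delta u=\kappa|u|^p$ reduces to \eqref{S} on multiplying $u$ by a constant.

The linear theory is well developed. Chen, Cheng, Wan and Yao \cite{CCWY} obtained the decay rates of $\cos(t\sqrt H)$ and $\sin(t\sqrt H)/\sqrt H$ on $\R^2$ for every type of threshold behavior. In other dimensions, decay follows from bounds for the wave operators \cite{EG,CSWY1,CSWY2}. A principal use of such estimates is to construct global small solutions of nonlinear equations, and this works when $p$ exceeds an exponent determined by the decay rate. The basic question is whether that exponent is the true threshold. For the wave equation this was the Strauss conjecture.

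For $V=0$, the test function method gives blow-up for data satisfying a sign condition, up to the Fujita-type exponents
\begin{equation}\label{Fujita}
\frac{n+2}{n-2}\quad\text{for \eqref{B1}},\qquad
1+\frac2n\quad\text{for \eqref{B0} and \eqref{S}}.
\end{equation}
For \eqref{B1} with $n=3,4$ this is sharp \cite{EL}, and for $n\le2$ the method covers every $p$. For \eqref{B1} with $n\ge5$, and for \eqref{B0} and \eqref{S} in all dimensions, there is a gap between \eqref{Fujita} and the range reached by decay estimates. To our knowledge, it has remained open whether small, rapidly decaying data in this gap give global solutions. The best known instance is \eqref{S} with $n=3$ and $p=2$, which lies at the upper end of the gap \cite{GH,GMS,Wang}.

We show that blow-up occurs throughout the interior of the gap, so the decay estimates give the true threshold. We also treat the upper endpoint in low dimensions, including the quadratic equation on $\R^3$.

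\subsection{Some notations}
\begin{itemize}
\item We write $\|\cdot\|_q$ for the $L^q(\R^n)$ norm and $\|\cdot\|_{q,\infty}$ for a norm on weak $L^q$. The dual exponent is $q'$, and $\jb x=1+|x|$.
\item Constants, including those implicit in $\lesssim$ and $\sim$, may depend on $n,p,V,f,g$. They never depend on $\e$.
\item We set $k=1$ for \eqref{B1}, and $k=0$ for \eqref{B0} and \eqref{S}. When $k=1$ we always assume $n\ge5$. For \eqref{S} we put $V=0$ and $g=0$.
\item We define
\[
\gamma=2+(n+2+4k)p-np^2,\qquad
p_k(n)=\frac{n+2+4k+\sqrt{(n+2+4k)^2+8n}}{2n}.
\]
Thus $\gamma>0$ exactly when $p<p_k(n)$.
\end{itemize}

\subsection{Main results}
We begin with the class of potentials.

\begin{definition}
A real potential $V$ is \emph{admissible} if $|V(x)|\lesssim\jb x^{-4}$, the wave operator
\[
W=\operatorname*{s-lim}_{t\to+\infty}e^{itH}e^{-it\Delta^2}
\]
is unitary on $L^2$, and $W,W^*$ are bounded on $L^q$ for all $1<q<\infty$.
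\end{definition}

The potential $V=0$ is admissible; for others see Subsection~\ref{back}. Throughout the paper $V$ is admissible, and $f,g$ are Schwartz functions which are not both zero.

Each of the three problems is an integral equation
\begin{equation}\label{IE}
z=\e z_L+\D(|z|^p),\qquad \D F(t)=\int_0^tK(t-s)F(s)\,ds,
\end{equation}
with the following ingredients:
\[
\begin{array}{c|c|c|c}
 & z & K(t) & z_L(t)\\ \hline
\eqref{B1}& u & \sin(t\sqrt H)/\sqrt H & \cos(t\sqrt H)f+K(t)g\\
\eqref{B0}& \partial_tu & \cos(t\sqrt H) & K(t)g-\sqrt H\sin(t\sqrt H)f\\
\eqref{S}& u & e^{it\Delta} & e^{it\Delta}f
\end{array}
\]
For $1<p\le p_k(n)$ put
\begin{equation}\label{r}
r=\max\Big\{2,\frac{n(p+1)}{n+2k}\Big\}.
\end{equation}
The \emph{lifespan} $T_\e$ is the supremum of those $T$ for which \eqref{IE} has a solution in $L^\infty([0,T];L^r)$. Such solutions are unique, and $\|z(t)\|_r$ is unbounded on $[0,T_\e)$ if $T_\e<\infty$; see Section~\ref{small}. By Sobolev embedding, this class contains all solutions with $z\in C([0,T];H^{1+k})$.

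\begin{theorem}\label{T1}
Consider \eqref{B1} with $n\ge5$. The following hold for all sufficiently small $\e>0$.
\begin{itemize}
\item[(i)] If $1<p<p_1(n)$, then $T_\e\lesssim\e^{-4p(p-1)/\gamma}$.
\item[(ii)] If $p_1(n)<p<\frac{n+4}{n-4}$, then \eqref{IE} has a global solution. It satisfies $\|z(t)\|_r\lesssim\e\jb t^{-\alpha}$ for some $r\in(2,p+1]$ and $\alpha>1/p$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
Consider \eqref{B0} or \eqref{S} with $n\ge1$. The following hold for all sufficiently small $\e>0$.
\begin{itemize}
\item[(i)] If $1<p<p_0(n)$, then $T_\e\lesssim\e^{-4p(p-1)/\gamma}$.
\item[(ii)] If $p>p_0(n)$ and $(n-2)p<n+2$, then \eqref{IE} has a global solution. It satisfies $\|z(t)\|_{p+1}\lesssim\e\jb t^{-\alpha}$ for some $\alpha>1/p$.
\item[(iii)] For \eqref{S} with $1+\frac2n<p<p_0(n)$, one has $T_\e\sim\e^{-4p(p-1)/\gamma}$.
\end{itemize}
\end{theorem}

\begin{remark}
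Parts (ii) follow from the classical argument of Strauss \cite{Strauss}, who treated \eqref{S}. We include them to identify the threshold. Their upper restrictions on $p$ come from the local theory in $L^r$. The new content is in parts (i) and (iii), where no sign condition is imposed on the data.
\end{remark}

\begin{remark}
When $f=0$, the proof of Theorem~\ref{T2} for \eqref{B0} needs the $L^q$ bounds on $W$ only to estimate $\cos(t\sqrt H)$ from $L^{(p+1)'}$ to $L^{p+1}$. Let $n=2$ and $|V|\lesssim\jb x^{-\mu}$ with $\mu>11$. Suppose that $H$ has no eigenvalues, and that zero is a regular point or a first-kind resonance. Then $W$ is unitary by short-range scattering theory, and \cite[Theorem 1.2]{CCWY} gives $\|\cos(t\sqrt H)\|_{L^1\to L^\infty}\lesssim|t|^{-1}$. Hence the critical power of \eqref{B0} for these plates is $p_0(2)=1+\sqrt2$.
\end{remark}

We next consider the critical power itself.

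\begin{theorem}\label{T3}
Consider any of \eqref{B1}, \eqref{B0}, \eqref{S} with $p=p_k(n)$. The following hold for all sufficiently small $\e>0$.
\begin{itemize}
\item[(i)] $T_\e\ge\exp(c\e^{-p(p-1)})$.
\item[(ii)] If $V=0$ and $n\le5+4k$, then $T_\e\le\exp(C\e^{-p(p-1)})$.
\end{itemize}
In particular, $\log T_\e\sim\e^{-2}$ for each of the equations
\begin{gather*}
i\partial_tu+\Delta u=|u|^2\ \text{ on }\R^3,\qquad
\partial_t^2u+\Delta^2u=(\partial_tu)^2\ \text{ on }\R^3,\\
\partial_t^2u+\Delta^2u=u^2\ \text{ on }\R^7.
\end{gather*}
\end{theorem}

Table~\ref{tab} collects the results. Two questions are left open. We do not prove blow-up at $p=p_k(n)$ when $V\ne0$ or $n>5+4k$. We also do not prove that the subcritical lifespan bound is sharp for the beam equations.

\begin{table}[ht]
\caption{Critical powers}\label{tab}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}\hline
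Equation & Fujita-type power & Critical power & Critical blow-up ($V=0$)\\ \hline
\eqref{B1}, $n\ge5$ & $\frac{n+2}{n-2}$ & $p_1(n)$ & $5\le n\le9$\\ \hline
\eqref{B0}, $n\ge1$ & $1+\frac2n$ & $p_0(n)$ & $1\le n\le5$\\ \hline
\eqref{S}, $n\ge1$ & $1+\frac2n$ & $p_0(n)$ & $1\le n\le5$\\ \hline
\end{tabular}
\end{table}

\subsection{Further background}\label{back}

\subsubsection{Wave operators}
The operator $W$ is unitary when $H$ has no eigenvalues. For $n\ge5$, Erdo\u gan and Green \cite{EG} proved its $L^q$-boundedness for $1<q<\infty$ when zero is regular and $V$ has enough decay and, in high dimensions, enough smoothness. Cheng, Soffer, Wu and Yao \cite{CSWY1,CSWY2} determined the range of $q$ in low dimensions for each type of threshold singularity.

\subsubsection{Wave equations}
For $\partial_t^2u-\Delta u=|u|^p$ the critical power was found in a long series of works, among them \cite{John,Sideris,GLS}. Blow-up at the critical power in high dimensions is due to Yordanov--Zhang \cite{YZ} and Zhou \cite{Zhou}.

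We borrow two ideas from this literature. The first is to bound $\int|u|^p$ from below by means of the outgoing free wave \cite{Sideris}. The second is to use a positive self-similar free solution in the critical case \cite{Zhou,ISW}. Ikeda, Sobajima and Wakasa \cite{ISW} combined both with the test function method \cite{MP}. Our equations have no finite speed of propagation, and we combine these ideas differently.

\subsubsection{Schr\"odinger equations without gauge invariance}
Ikeda and Wakasugi \cite{IW} proved small-data blow-up for \eqref{S} when $p\le1+2/n$. Ikeda and Inui \cite{II} reached larger $p$ by using slowly decaying data. The closest earlier work known to us is that of Miyazaki and Sobajima \cite{MS}. They showed that below $p_0(n)$ there are no scattering states in a weighted Sobolev space, and so identified $p_0(n)$ as a real obstruction. Failure of scattering does not by itself imply blow-up.

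On $\R^3$, small solutions are global for the nonlinearities $u^2$ and $\bar u^2$; see \cite{GMS}. For $|u|^2$, Ginibre and Hayashi \cite{GH} proved almost global existence. Wang \cite{Wang} singled out the growth near zero frequency as the difficulty, and proved global existence when the nonlinearity carries a small positive number of derivatives. Theorem~\ref{T3} shows that, without such a derivative, this growth ends in blow-up.

\subsection{The ideas of the proof}
The argument compares two exponents:
\begin{equation}\label{ab}
a=n+2-2(k+1)p',\qquad b=n+1-\frac{np}2,\qquad b-a=\frac{\gamma}{2(p-1)}.
\end{equation}
If the solution lives until time $2R^2$, the test function method gives
\[
\int_0^{R^2}\!\!\int_{|x|\sim R}|z|^p\,dx\,dt\lesssim R^a .
\]
The free wave crosses the region $|x|\sim R$ much earlier, at time $t\sim R$, and contributes $\e^pR^b$ to this integral. So perturbation theory is needed only up to the \emph{square root} of the lifespan. When $b>a$ it is valid that long, and blow-up follows.

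At the critical power $a=b$, and this comparison gives no contradiction. We then follow waves of every wavelength $\lambda\ge1$. Let $Z(\lambda)$ be the scale-invariant amplitude at wavelength $\lambda$, and let $m(R)$ be the mass of $|z|^p$ at spatial scale $R$, divided by $R^a$. Different wavelengths reach distance $R$ at the different times $t\sim\lambda R$, so their contributions add. In turn, the positive source at scale $\lambda$ must emit a wave of about that wavelength. Schematically,
\[
m(R)\gtrsim\int_1^R|Z(\lambda)|^p\,\frac{d\lambda}\lambda,\qquad
|Z(\lambda)|\gtrsim m(\lambda)\ \text{ on average}.
\]
The second inequality uses a free Schr\"odinger wave with values in a half-plane. Together they give a Riccati inequality in the variable $\log R$, with initial value $\e^p$. This is incompatible with $m\lesssim1$ once $\log R\gg\e^{-p(p-1)}$. After an initial stage, the argument uses no smallness of the solution: the test function bound controls every error.

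\section{Linear estimates and two basic lemmas}
This section contains the upper and lower bounds for the linear flow, the test function bound, and the statement of the positivity lemma.

\subsection{Decay estimates}
For $2\le q<\infty$ put
\[
\beta_q=n\Big(\frac12-\frac1q\Big),\qquad \frac1{q^*}=\frac1{q'}+\frac{2k}n .
\]
We call $q$ \emph{allowed} if $\beta_q<1$ and $q^*>1$. For $k=1$ the last condition means $q<n/2$.

\begin{lemma}\label{decay}
{\rm(i)} If $q$ is allowed and $\sigma=2/(2-\beta_q)$, then for $t>0$
\begin{gather}
\|K(t)F\|_q\lesssim t^{-\beta_q}\|F\|_{q^*},\qquad
\|z_L(t)\|_q\lesssim\jb t^{-\beta_q},\label{disp}\\
\|\D F\|_{L^\infty_tL^2_x}\lesssim\|F\|_{L^\sigma_tL^{q^*}_x}.\label{str}
\end{gather}
{\rm(ii)} Let $r\ge2$, $r>p$ and $\frac{n(p+1)}{n+2k}\le r\le p+1$. Then
\begin{equation}\label{kernel}
\|K(t)F\|_r\lesssim t^{-\alpha}\|F\|_{r/p},\qquad
\alpha:=\frac{n(p-1)}{2r}-k\le\beta_r .
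\end{equation}
\end{lemma}

\begin{proof}
Since $\sqrt H=W(-\Delta)W^*$, the bounds on $K$ and $\D$ reduce to $V=0$. The operator $(-\Delta)^{-k}$ maps $L^{q^*}$ to $L^{q'}$. So the bounds on $K$ and $\D$ in (i) follow from
\begin{equation}\label{free}
\|e^{it\Delta}\|_{L^{q'}\to L^q}\lesssim|t|^{-\beta_q}
\end{equation}
and the dual non-endpoint Strichartz estimate \cite{KT}.

The bound on $z_L$ is clear for \eqref{S}. For the beam equations,
\begin{equation}\label{h}
z_L(t)=\re\big(We^{it\Delta}W^*h\big),\qquad
h=\begin{cases}f+iH^{-1/2}g,&k=1,\\ g-i\sqrt Hf,&k=0.\end{cases}
\end{equation}
The functions $W^*g$, $W^*f$ and $\Delta^2W^*f=W^*Hf$ belong to $L^s$ for all $1<s<\infty$. Hence so does $\Delta W^*f$. Therefore $W^*h\in L^{q'}$ for each allowed $q$, including $q=2$, and \eqref{free} gives the bound for $t\ge1$. For $t\le1$ we use $h\in D(\sqrt H)=H^2$ and Sobolev embedding.

For $k=0$, part (ii) is \eqref{free}. For $k=1$ we may take $t=1$ by scaling. The low-frequency part of $\sin(\Delta)/\Delta$ has a Schwartz kernel. The high-frequency part of $\Delta^{-1}$ maps $L^{r/p}$ to $L^{r'}$, since $r/p>1$ and $0\le p/r-1/r'\le2/n$. We conclude by \eqref{free}.
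\end{proof}

\begin{lemma}\label{out}
There are $0<c_1<c_2$ such that, for all large $t$,
\[
\int_{c_1t\le|x|\le c_2t}|z_L(t,x)|\,dx\gtrsim t^{n/2}.
\]
\end{lemma}

\begin{proof}
If $\widehat\phi\in C_c^\infty(\R^n\setminus\{0\})$, then non-stationary phase gives, for $t\ge1$,
\[
\|(W-1)e^{it\Delta}\phi\|_2\le\int_0^\infty\|Ve^{-is\Delta^2+it\Delta}\phi\|_2\,ds
\lesssim\int_0^\infty(s+t)^{-4}ds .
\]
By density, $(W-1)e^{it\Delta}\to0$ strongly as $t\to+\infty$. Thus \eqref{h} yields $z_L=\re(e^{it\Delta}W^*h)+o(1)$ in $L^2$.

Since $h\ne0$, we can choose $\phi$ as above with $\langle W^*h,\phi\rangle\ne0$. As $e^{2it\Delta}\to0$ weakly,
\[
\langle z_L(t),e^{it\Delta}\phi\rangle\to\tfrac12\langle W^*h,\phi\rangle\ne0 .
\]
For \eqref{S} we simply choose $\phi$ with $\langle f,\phi\rangle\neq0$. The wave $e^{it\Delta}\phi$ is $O(t^{-n/2})$, and its $L^2$ norm outside a suitable region $c_1t\le|x|\le c_2t$ tends to zero. Since $z_L$ is bounded in $L^2$, the lemma follows.
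\end{proof}

\subsection{The exponents}\label{expo}
For $k=1$ and $n\ge5$, the values of $\gamma$ at $p=\frac{n+2}{n-2}$ and at $p=\frac n2$ are
\[
\frac{4(n^2-4n-4)}{(n-2)^2}>0\qquad\text{and}\qquad 2+3n+\frac{n^2}2-\frac{n^3}4<0 .
\]
For $k=0$ we have $\gamma=2$ at $p=1+\frac2n$. Hence
\begin{equation}\label{order}
1+\frac4n<\frac{n+2}{n-2}<p_1(n)<\frac n2,\qquad 1+\frac2n<p_0(n).
\end{equation}

Let $1<p\le p_k(n)$, let $r$ be given by \eqref{r}, and put
\[
\beta=\beta_r,\qquad \theta=1-\alpha-(p-1)\beta .
\]
If $r=n(p+1)/(n+2k)$, direct computation gives
\begin{equation}\label{main}
r^*=\frac rp,\qquad \alpha=\beta=\frac{n(p-1)-4k}{2(p+1)},\qquad
\theta=1-p\beta=\frac\gamma{2(p+1)} .
\end{equation}
In the remaining case $k=1$, $p<1+\frac4n$ and $r=2$. Then $\beta=0$, $\theta=2-\frac{n(p-1)}4$, and $\gamma-2p\theta=2+2p-\frac{np(p-1)}2>0$.

In both cases, \eqref{order} shows that $r$ is allowed and satisfies the hypotheses of Lemma~\ref{decay}(ii). Moreover $\alpha\le\beta\le1/p$, and
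\begin{equation}\label{room}
0<2p\theta<\gamma\qquad\text{if }p<p_k(n).
\end{equation}

At $p=p_k(n)$, the identities \eqref{main} hold, $r>2$, and
\begin{equation}\label{crit}
\beta=\frac1p,\qquad a=b=\frac n2-2k-\frac1p>0 .
\end{equation}
The positivity of $a$ follows from \eqref{ab} and \eqref{order}.

\subsection{Two basic lemmas}
The first lemma is a local form of the standard test function estimate \cite{MP}.

\begin{lemma}\label{test}
Let $1<p\le p_k(n)$, $R\ge1$, $2R^2<T_\e$ and $x_0\in\R^n$. Suppose that $|V(x)|\lesssim R^{-4}$ for $|x-x_0|\le2R$. Then
\[
\int_0^{R^2}\!\!\int_{|x-x_0|\le R}|z|^p\,dx\,dt\lesssim R^a+\e\int_{|x-x_0|\le2R}(|f|+|g|)\,dx .
\]
\end{lemma}

\begin{proof}
Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Fix an integer $\ell\ge4p'$, and set
\[
\chi(t)=\chi_0(t/R^2)^\ell,\qquad \varphi(x)=\chi_0(|x-x_0|/R)^\ell,\qquad
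\widetilde\chi(t)=\int_t^\infty\chi(s)\,ds .
\]
Note that $\widetilde\chi\le2R^2\chi$. For \eqref{B1}, \eqref{B0} and \eqref{S} respectively, the finite quantity $J=\iint_{t>0}|z|^p\chi\varphi$ equals
\begin{gather*}
\iint z\,(\chi''\varphi+\chi H\varphi)-\e\int g\varphi,\\
\iint z\,(-\chi'\varphi+\widetilde\chi H\varphi)-\e\int g\varphi+\e\widetilde\chi(0)\int fH\varphi,\\
-\iint z\,(\chi'\varphi+i\chi\Delta\varphi)-\e\int f\varphi .
\end{gather*}
These are the weak forms of \eqref{IE}. They hold by the spectral theorem for a source in $L^1_tL^2_x$, and extend to a source in $L^1_tL^{r/p}_x$ by \eqref{kernel} and density.

In each line the factor multiplying $z$ is $O\big(R^{-2(k+1)}(\chi\varphi)^{1/p}\big)$. H\"older's inequality gives
\[
J\lesssim R^{a/p'}J^{1/p}+\e\int_{|x-x_0|\le2R}(|f|+|g|),
\]
and Young's inequality finishes the proof.
\end{proof}

For $\re\tau>0$ let $E_\tau(x)=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}$, so that $e^{it\Delta}E_\tau=E_{\tau+it}$. For $\lambda>0$ and $t\in\R$, the explicit formula gives
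\begin{equation}\label{gauss}
|E_{\lambda^2+it}|+\lambda^2|\Delta E_{\lambda^2+it}|\lesssim(\lambda\rho)^{-n/2}e^{-|x|^2/8\rho^2},
\qquad \rho=\lambda+\frac{|t|}\lambda .
\end{equation}
Given $A,B>0$ with $A+B=n/2$, define
\begin{equation}\label{Phi}
\Phi_\tau(x)=\int_0^\infty\sigma^{B-1}E_{\sigma+\tau}(x)\,d\sigma .
\end{equation}
Up to a positive constant, this is $e^{\tau\Delta}|x|^{-2A}$. The next lemma is proved in Section~\ref{posproof}.

\begin{lemma}\label{pos}
Let $p=p_k(n)$ and $n\le5+4k$. One can choose $A$ with $a<2A<n$, a unimodular number $\varsigma$, and $c>0$, such that for all $\mu>0$ and $x\in\R^n$
\begin{align*}
\re\big(\varsigma\,\Phi_{\mu^2-it}(x)\big)&\ge0&&\text{for }t\ge0,\\
\re\big(\varsigma\,\Phi_{\mu^2-it}(x)\big)&\ge c(\mu+|x|)^{-2A}&&\text{for }0\le t\le c\mu^2 .
\end{align*}
\end{lemma}

\section{Small solutions and the supercritical case}\label{small}
Here we set up the perturbation theory and prove the global existence statements. All contraction arguments use the inequality
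\begin{equation}\label{lip}
\big||z+v_1|^p-|z+v_2|^p\big|\lesssim\big(|z|^{p-1}+|v_1|^{p-1}+|v_2|^{p-1}\big)|v_1-v_2| .
\end{equation}

For $p\le p_k(n)$ the kernel in \eqref{kernel} is locally integrable in time. The usual contraction argument for Volterra equations then gives local existence and uniqueness in $L^\infty_tL^r_x$. It also allows the solution to be continued as long as $\|z(t)\|_r$ stays bounded.

\begin{proposition}\label{pert}
Let $\Theta(T)=T^\theta$ if $1<p<p_k(n)$, and $\Theta(T)=\log T$ if $p=p_k(n)$. If $T\ge2$ and $\e^{p-1}\Theta(T)$ is sufficiently small, then the solution exists on $[0,T]$, and there
\[
\|z(t)-\e z_L(t)\|_r\lesssim\e^p\Theta(T)\jb t^{-\beta}.
\]
\end{proposition}

\begin{proof}
For $0\le t\le T$ we have
\[
\int_0^t(t-s)^{-\alpha}\jb s^{-p\beta}ds\lesssim\Theta(T)\jb t^{-\beta}.
\]
By Lemma~\ref{decay} and \eqref{lip}, the right side of \eqref{IE} is therefore a contraction on a ball of radius $C\e$ for the norm $\sup_{t\le T}\jb t^\beta\|z(t)\|_r$. The same estimate bounds the Duhamel term.
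\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1}(ii) and~\ref{T2}(ii)]
We look for $r$ as in Lemma~\ref{decay}(ii) with $1/p<\alpha<1$. For $k=0$, the choice $r=p+1$ works.

For $k=1$, the exponent $\alpha$ decreases continuously with $r$, and $\alpha<1$ at $r=p+1$. At $r=n(p+1)/(n+2)$, which exceeds $2$, we have $p\alpha>1$ because $\gamma<0$. At $r=p$ we have $p\alpha>1$ because $p>\frac{n+2}{n-2}$. So a suitable $r$ exists between the larger of these two values and $p+1$.

We have $\|z_L(t)\|_r\lesssim\jb t^{-\alpha}$. For $k=0$ this is \eqref{disp}. For $k=1$ it follows from \eqref{kernel} and \eqref{free} when $t\ge1$, and from $H^2\subset L^r$ when $t\le1$. Finally,
\[
\int_0^t(t-s)^{-\alpha}\jb s^{-p\alpha}ds\lesssim\jb t^{-\alpha},
\]
so the contraction argument works on $[0,\infty)$.
\end{proof}

\section{The subcritical case}
We first prove blow-up for all three equations. We then show that the bound is sharp for \eqref{S}.

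\subsection{The upper bound}

\begin{proof}[Proof of Theorems~\ref{T1}(i) and~\ref{T2}(i)]
Let $R=M\e^{-2p(p-1)/\gamma}$, where $M$ is a large constant to be fixed. By \eqref{room}, $\e^{p-1}R^\theta\to0$ as $\e\to0$. So Proposition~\ref{pert} applies with $T=2R$. For $R\le t\le2R$, H\"older's inequality gives
\[
\int_{|x|\le c_2t}|z-\e z_L|\,dx\lesssim\e^pR^\theta\,t^{n-n/r-\beta}=o(1)\,\e t^{n/2}.
\]
Let $\Omega=\{c_1R\le|x|\le2c_2R\}$. By Lemma~\ref{out}, $\int_\Omega|z(t)|\,dx\gtrsim\e R^{n/2}$ for these $t$. Applying H\"older's inequality again,
\begin{equation}\label{lower}
\int_R^{2R}\!\!\int_\Omega|z|^p\,dx\,dt\gtrsim\e^pR^b .
\end{equation}

Cover $\Omega$ by $O(1)$ balls of radius $\rho=c_1R/4$ centered in $\Omega$. Their doubles lie in $\{|x|\ge c_1R/2\}$. There $|V|\lesssim\rho^{-4}$, and the $L^1$ norms of $f$ and $g$ decay faster than any power of $R$. Also $2R\le\rho^2$ for small $\e$.

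If $T_\e>2\rho^2$, then Lemma~\ref{test} bounds the left side of \eqref{lower} by $CR^a$. By \eqref{ab} this gives
\[
M^{b-a}=\e^pR^{b-a}\le C',
\]
with $C'$ independent of $M$. This is false for large $M$. Hence $T_\e\le2\rho^2\lesssim\e^{-4p(p-1)/\gamma}$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{T2}(iii)]
Here $r=p+1$ and $(p+1)\beta=n(p-1)/2>1$, that is, $\beta>\theta$. Put $\delta=\beta-\theta/2$, and for $T\ge2$ define
\[
\|v\|_X=\sup_{0\le t\le T}\big(\|v(t)\|_2+\jb t^\delta\|v(t)\|_r\big).
\]
We solve $v=\D(|\e z_L+v|^p)$ in $X$. In view of \eqref{lip}, there are three kinds of source to estimate.

\emph{The source $F=|z_L|^p$.}
We have $\|z_L(s)\|_\infty\lesssim\jb s^{-n/2}$. We also have
\[
\big|\nabla|z_L|\big|\le\frac{|(x+2is\nabla)z_L|}{2s},\qquad \|(x+2is\nabla)z_L(s)\|_2=\|xf\|_2 .
\]
Hence $\|F(s)\|_2+\jb s\|\nabla F(s)\|_2\lesssim\jb s^{-(p+1)\beta}$. In particular $\D F$ is bounded in $L^2$. Since $\dot H^\beta\subset L^r$, we also get $\|K(t-s)F(s)\|_r\lesssim\jb s^{-(p+2)\beta}$. This suffices for $t\le4$. For $t\ge4$ we use it when $s>\sqrt t$, and we use \eqref{disp} otherwise:
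\[
\|\D F(t)\|_r\lesssim t^{-\beta}\int_0^{\sqrt t}\jb s^{-p\beta}ds+\int_{\sqrt t}^\infty s^{-(p+2)\beta}ds\lesssim t^{-\delta}.
\]
Thus $\|\D F\|_X\lesssim1$.

\emph{Sources with $|F|\le|z_L|^{p-1}|v|$.}
By H\"older's inequality,
\[
\|F(s)\|_2\lesssim\jb s^{-(p+1)\beta}\|v\|_X,\qquad
\|F(s)\|_{r'}\le\|z_L\|_{2r}^{p-1}\|v\|_2\lesssim\jb s^{-p\beta}\|v\|_X .
\]
So $\|\D F\|_X\lesssim T^{\theta/2}\|v\|_X$.

\emph{Sources with $|F|\le|v_1|^{p-1}|v_2|$.}
Normalize $\|v_j\|_X=1$. Then $\|F(s)\|_{r'}\le\jb s^{-p\delta}$, where $p\delta<1$. We compute
\[
1-\beta-(p-1)\delta=\frac\gamma4,\qquad
1-\frac\beta2-p\delta=\frac\gamma4-\frac{\beta-\theta}2<\frac\gamma4 .
\]
Thus \eqref{disp} and \eqref{str} give $\|\D F\|_X\lesssim T^{\gamma/4}$.

We therefore have a contraction on a ball of radius $C\e^p$ whenever
\[
\e^{p-1}T^{\theta/2}+\e^{p(p-1)}T^{\gamma/4}
\]
is small. Take $T=c\e^{-4p(p-1)/\gamma}$ with $c$ small. The second term equals $c^{\gamma/4}$, and the first is $O(\e^{(p-1)/(p+1)})$. Together with part (i), this proves the claim.
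\end{proof}

\section{The critical case}
This section is devoted to Theorem~\ref{T3}. Throughout it, $p=p_k(n)$, so that \eqref{main} and \eqref{crit} hold.

\subsection{The lower bound}
Proposition~\ref{pert} gives only $\log T_\e\gtrsim\e^{-(p-1)}$. By working in weak $L^r$, we remove the logarithm from all terms that contain the free wave.

\begin{proof}[Proof of Theorem~\ref{T3}(i)]
For $T\ge2$ let
\[
\|v\|_X=\sup_{0\le t\le T}\big(\|v(t)\|_2+\jb t^\beta\|v(t)\|_{r,\infty}\big).
\]
By interpolation, $\|v(t)\|_q\lesssim\jb t^{-\beta_q}\|v\|_X$ for each $2\le q<r$. By \eqref{disp}, $\|z_L\|_X\lesssim1$, and $z_L$ has the same decay for all $q$ in a neighborhood of $r$.

\emph{Sources with $|F|\le|z_L|^{p-1}|v|$ and $\|v\|_X=1$.}
For $q$ close to $r$, write $1/q^*=(p-1)/q_1+1/q_2$, where $q_1,q_2$ are close to $r$ and $q_2<r$. H\"older's inequality and $p\beta=1$ give
\begin{equation}\label{Fq}
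\|F(s)\|_{q^*}\lesssim\jb s^{-np/2+n/q^*}=\jb s^{-1+\beta_q-\beta}.
\end{equation}
Taking $q=r$ in \eqref{str} and \eqref{disp}, we find $\|\D F(t)\|_2\lesssim1$ for all $t$, and $\|\D F(t)\|_r\lesssim1$ for $t\le1$.

For $t\ge1$, choose $q_-<r<q_+$ with $\beta_{q_\pm}=\beta\pm\delta$ and $\delta>0$ small. Given $S>0$, write $\D F(t)=I_++I_-$, where $I_+$ is the part $s\le S$ of the integral and $I_-$ is the part $s>S$. By \eqref{disp} and \eqref{Fq},
\[
\|I_+\|_{q_+}\lesssim t^{-\beta}(S/t)^\delta,\qquad
\|I_-\|_{q_-}\lesssim t^{-\beta}(S/t)^{-\delta}.
\]
Since $S$ is arbitrary and $L^{r,\infty}=(L^{q_-},L^{q_+})_{1/2,\infty}$, we obtain $\|\D F(t)\|_{r,\infty}\lesssim t^{-\beta}$. Thus $\|\D F\|_X\lesssim1$, uniformly in $T$.

\emph{Sources with $|F|\le|v_1|^{p-1}|v_2|$ and $\|v_j\|_X=1$.}
Now $\|F(s)\|_{r^*,\infty}\lesssim\jb s^{-1}$. By real interpolation, the bound on $K(t)$ in \eqref{disp} also holds from $L^{r^*,\infty}$ to $L^{r,\infty}$. Hence
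\[
\|\D F(t)\|_{r,\infty}\lesssim\jb t^{-\beta}\log T .
\]
If $q$ is slightly larger than $r$, then $2<pq^*<r$, so \eqref{Fq} still holds. For $q$ close enough to $r$, its right side belongs to $L^\sigma(0,\infty)$, with $\sigma$ as in Lemma~\ref{decay}. Then \eqref{str} bounds $\D F$ in $L^2$. Thus $\|\D F\|_X\lesssim\log T$.

By \eqref{lip}, the map $v\mapsto\D(|\e z_L+v|^p)$ is a contraction on a ball of radius $C\e^p$ in $X$ when $\e^{p-1}+\e^{p(p-1)}\log T$ is small. Let $v$ be its fixed point and $z=\e z_L+v$. Then $|z|^p\in L^\infty_tL^{q^*}_x$ for some allowed $q>r$. By \eqref{disp}, $v\in L^\infty([0,T];L^q\cap L^2)$. Hence $z\in L^\infty([0,T];L^r)$ and $T_\e\ge T$.
\end{proof}

\subsection{The amplitudes}
From now on $V=0$ and $n\le5+4k$. Let $A$ be as in Lemma~\ref{pos}, and put
\[
\eta=\frac n2-a>0,\qquad \delta=\min\{\eta,a,2A-a\},\qquad
\Lambda=\e^{-(p+1)/\delta},\qquad N=n+1 .
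\]
Fix any $R_*$ with $2R_*^2<T_\e$. Our aim is to show that $\log R_*\lesssim\e^{-p(p-1)}$, so we may assume $R_*\ge\Lambda^5$.

Write $d\nu=|z(s,x)|^p\,dx\,ds$. Summing Lemma~\ref{test} over a lattice of balls, and using $a>0$, we get
\begin{equation}\label{mass}
\int_{s\le R^2}\jb{x/R}^{-N}d\nu\lesssim R^a,\qquad 1\le R\le R_* .
\end{equation}

Let $w_0=f$ for \eqref{S}, and $w_0=g+i\Delta f$ for the beam equations. Define
\[
w(t)=\e e^{it\Delta}w_0+\int_0^te^{i(t-s)\Delta}|z(s)|^p\,ds .
\]
Comparing with \eqref{IE}, we see that
\begin{equation}\label{zw}
\Delta z=\im w\ \text{ for \eqref{B1}},\qquad z=\re w\ \text{ for \eqref{B0}},\qquad z=w\ \text{ for \eqref{S}}.
\end{equation}
Since $w_0\ne0$, after a translation we may assume $(e^\Delta w_0)(0)\ne0$.

For $\lambda\ge1$ set
\[
Z(\lambda,t)=\lambda^{n-a}\int w(t)E_{\lambda^2-it}\,dx,\qquad
\widetilde Z(\lambda,t)=\lambda^{n-a}\int\overline{w(t)}\,E_{\lambda^2-it}\,dx .
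\]
From the definition of $w$,
\begin{align}
\lambda^{a-n}Z(\lambda,t)&=\e\int w_0E_{\lambda^2}\,dx+\int_{s\le t}E_{\lambda^2-is}\,d\nu,\label{Z}\\
\lambda^{a-n}\widetilde Z(\lambda,t)&=\e\int\overline{w_0}\,E_{\lambda^2-2it}\,dx+\int_{s\le t}E_{\lambda^2-i(2t-s)}\,d\nu .\label{Zt}
\end{align}
The next lemma says that a wave, once emitted, is hardly changed by the later evolution.

\begin{lemma}\label{freeze}
Let $1\le\lambda\le R_*$. Then $|Z(\lambda,t)|\lesssim1$ for $0\le t\le\lambda R_*$. Moreover, for $\lambda^2\le t\le t'\le\lambda R_*$,
\[
|Z(\lambda,t')-Z(\lambda,t)|+|\widetilde Z(\lambda,t)|\lesssim(\lambda^2/t)^\eta .
\]
\end{lemma}

\begin{proof}
Let $\lambda^2\le S\le\lambda R_*$ and $R=S/\lambda$. Then $1\le R\le R_*$ and $S\le R^2$. By \eqref{gauss}, $|E_{\lambda^2-is}|\lesssim S^{-n/2}\jb{x/R}^{-N}$ for $S/2\le s\le2S$. By \eqref{mass},
\[
\lambda^{n-a}S^{-n/2}\int_{s\le S}\jb{x/R}^{-N}d\nu\lesssim\lambda^{n-a}S^{-n/2}(S/\lambda)^a=(\lambda^2/S)^\eta .
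\]
Summing over dyadic $S$ between $t$ and $t'$ bounds the difference of the values of $Z$. Taking $S=t$ bounds the last term of \eqref{Zt}. The data contribute $O(\e\lambda^{n-a}t^{-n/2})$ to $\widetilde Z$, which is smaller.

Finally, \eqref{gauss} and \eqref{mass} with $R=\lambda$ give $|Z(\lambda,t)|\lesssim1$ for $t\le\lambda^2$. The difference bound extends this to $t\le\lambda R_*$.
\end{proof}

Let $C_0$ be a large constant. For $1\le\lambda\le R_*/\Lambda$ define
\[
\zeta(\lambda)=\big(|Z(\lambda,\Lambda\lambda^2)|-C_0\Lambda^{-\eta}\big)_+,\qquad
Y(\lambda)=\int_1^\lambda\zeta(\mu)^p\,\frac{d\mu}\mu .
\]
For $1\le R\le R_*$ define
\[
m(R)=R^{-a}\int_{s\le R^2/\Lambda}\jb{x/R}^{-N}d\nu .
\]
By \eqref{mass}, $m(R)\lesssim1$.

\subsection{The upper bound}
We now prove the two inequalities described in the introduction.

\begin{proposition}\label{deposit}
For $2\Lambda\le R\le R_*$ we have $\e^p\lesssim Y(R/\Lambda)\lesssim m(R)$.
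\end{proposition}

\begin{proof}
Since $\e^{p-1}\log\Lambda\to0$, Proposition~\ref{pert} gives $\|z(s)\|_r^p\lesssim\e^p\jb s^{-1}$ for $s\le4\Lambda$. As $(r/p)'\ge2$, we have $\|E_{\lambda^2-is}\|_{(r/p)'}\lesssim1$ for $\lambda\ge1$. Hence \eqref{Z} yields
\[
Z(\lambda,\Lambda\lambda^2)=\e\lambda^{n-a}(e^{\lambda^2\Delta}w_0)(0)+O(\e^p\log\Lambda),\qquad1\le\lambda\le2 .
\]
Also $\Lambda^{-\eta}\le\e^{p+1}$. So $\zeta\gtrsim\e$ on a fixed interval $[1,1+c]$, and $Y(2)\gtrsim\e^p$.

Next let $1\le\lambda\le R/\Lambda$ and $t=\lambda R$, so that $\Lambda\lambda^2\le t\le\lambda R_*$. By \eqref{zw},
\[
\lambda^{n-a}\Big|\int z(t)\,\Delta^kE_{\lambda^2-it}\,dx\Big|\ge\tfrac12|Z(\lambda,t)|-\tfrac12|\widetilde Z(\lambda,t)| .
\]
If $C_0$ is large enough, Lemma~\ref{freeze} and \eqref{gauss} give
\[
\zeta(\lambda)\lesssim\lambda^{n-a-2k}(\lambda R)^{-n/2}\int|z(\lambda R,x)|\jb{x/R}^{-N}dx .
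\]
By \eqref{crit}, $p(\frac n2-a-2k)=1$ and $\frac{np}2-n=1-a$. H\"older's inequality therefore yields
\[
\zeta(\lambda)^p\lesssim\lambda R^{1-a}\int|z(\lambda R,x)|^p\jb{x/R}^{-N}dx .
\]
Integrate against $d\lambda/\lambda$ over $[1,R/\Lambda]$, and substitute $s=\lambda R$.
\end{proof}

\begin{proposition}\label{emit}
There is a nonnegative function $\omega\in L^1((1,\infty),ds/s)$, independent of $\e$, such that
\[
m(\mu)\lesssim\int_\mu^{\Lambda\mu}\omega(\lambda/\mu)\,\zeta(\lambda)\,\frac{d\lambda}\lambda,
\qquad2\Lambda\le\mu\le R_*/\Lambda^3 .
\]
\end{proposition}

\begin{proof}
Put $L=\Lambda^3\mu\le R_*$ and $t_0=\mu L$.

\emph{Step 1. Truncation of the positive wave.}
In the integral \eqref{Phi} for $\Phi_{\mu^2-is}$, substitute $\sigma=\lambda^2-\mu^2$ and keep only the part
\[
\Psi(s,x)=\int_\mu^L2\lambda(\lambda^2-\mu^2)^{B-1}E_{\lambda^2-is}(x)\,d\lambda .
\]
Since $|E_{\lambda^2-is}|\lesssim\lambda^{-n}$, we have $|\Phi_{\mu^2-is}-\Psi|\lesssim L^{-2A}$. If $s\le t_0$ and $\mu\le\lambda\le L$, the width $\rho$ in \eqref{gauss} is at most $2L$. So we also have $|\Psi|\lesssim\mu^{-2A}e^{-|x|^2/32L^2}$ for $s\le t_0$.

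We claim that, for $0\le s\le t_0$ and all $x$,
\begin{equation}\label{Psi}
\re(\varsigma\Psi)\ge c\mu^{-2A}\jb{x/\mu}^{-N}\mathbf 1_{\{s\le\mu^2/\Lambda\}}
-CL^{-2A}(\log\Lambda)^N\jb{x/L}^{-N}.
\end{equation}
For $|x|\le L\log\Lambda$ this follows from Lemma~\ref{pos} and the first bound above. For $|x|>L\log\Lambda$, the Gaussian factor beats every power of $\Lambda$, so $|\Psi|\lesssim L^{-2A}\jb{x/L}^{-N}$. In this region the first term on the right of \eqref{Psi} obeys the same bound, because $N>2A$. This proves the claim.

\emph{Step 2. Integration against the source.}
Integrate \eqref{Psi} against $\nu$ over $s\le t_0$, and use \eqref{mass} with $R=L$. Since $(\mu/L)^{2A-a}(\log\Lambda)^N\lesssim\Lambda^{-\delta}$, we obtain
\[
m(\mu)\lesssim\mu^{2A-a}\Big|\int_{s\le t_0}\Psi\,d\nu\Big|+\Lambda^{-\delta}.
\]
Let $\omega(s)=2s^{2+a-n}(s^2-1)^{B-1}$. This function is integrable near $s=1$ and is $O(s^{a-2A})$ at infinity. By \eqref{Z},
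\[
\mu^{2A-a}\int_{s\le t_0}\Psi\,d\nu
=\int_\mu^L\omega(\lambda/\mu)\big(Z(\lambda,t_0)+O(\e\lambda^{-a})\big)\frac{d\lambda}\lambda .
\]
The data term contributes $O(\Lambda^{-a})$. Since $t_0\le\lambda R_*$, Lemma~\ref{freeze} applies throughout the range of integration. It shows that the range $\lambda>\Lambda\mu$ contributes $O(\Lambda^{a-2A})$. For $\lambda\le\Lambda\mu$ we have $t_0\ge\Lambda\lambda^2$, so the same lemma gives $|Z(\lambda,t_0)|\le\zeta(\lambda)+C\Lambda^{-\eta}$. Altogether,
\[
m(\mu)\lesssim\int_\mu^{\Lambda\mu}\omega(\lambda/\mu)\zeta(\lambda)\frac{d\lambda}\lambda+\Lambda^{-\delta}.
\]
The last term equals $\e^{p+1}$. It can be absorbed, since $m(\mu)\gtrsim\e^p$ by Proposition~\ref{deposit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(ii)]
Let $2\Lambda\le R\le R_*/\Lambda^3$. Propositions~\ref{deposit} and~\ref{emit}, together with Jensen's inequality and Fubini's theorem, give
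\[
\int_{2\Lambda}^RY(\mu/\Lambda)^p\frac{d\mu}\mu
\lesssim\int_{2\Lambda}^R\int_\mu^{\Lambda\mu}\omega(\lambda/\mu)\zeta(\lambda)^p\frac{d\lambda}\lambda\frac{d\mu}\mu
\lesssim Y(\Lambda R).
\]
Set $y(\ell)=Y(e^\ell)$, $\ell_0=\log\Lambda$ and $\ell_*=\log R_*$. The function $y$ is nondecreasing, and by Proposition~\ref{deposit} it is bounded by a constant $C$ on $[0,\ell_*-\ell_0]$. Moreover,
\[
y(\log2)\ge c\e^p,\qquad
y(\ell+2\ell_0)\ge c\int_{\log2}^\ell y(s)^p\,ds\quad\text{for }\log2\le\ell\le\ell_*-4\ell_0 .
\]

Define $y_j=2^jc\e^p$, and
\[
s_0=\log2,\qquad s_{j+1}=s_j+2c^{-1}y_j^{1-p}+2\ell_0 .
\]
By induction, $y(s_j)\ge y_j$ as long as $s_j\le\ell_*-2\ell_0$. There is $J\lesssim\log(1/\e)$ with $y_J>C$, and so $s_J>\ell_*-2\ell_0$. Summing the geometric series,
\[
\ell_*\lesssim\e^{-p(p-1)}+\big(\log(1/\e)\big)^2\lesssim\e^{-p(p-1)}.
\]
This holds for every $R_*$ with $2R_*^2<T_\e$, and the theorem follows.
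\end{proof}

\section{The proof of Lemma~\ref{pos}}\label{posproof}
It remains to construct the free wave with values in a half-plane.

\begin{proof}[Proof of Lemma~\ref{pos}]
For $\tau>0$, the substitution $s=\tau/(\sigma+\tau)$ in \eqref{Phi} gives
\begin{equation}\label{kummer}
\Phi_\tau(x)=(4\pi)^{-n/2}\tau^{-A}\int_0^1s^{A-1}(1-s)^{B-1}e^{-s|x|^2/4\tau}ds .
\end{equation}
By analyticity this holds for $\re\tau>0$. For $t>0$ it has the bounded boundary value
\begin{gather*}
\Phi_{it}(x)=(4\pi)^{-n/2}t^{-A}e^{-i\pi A/2}\,I\Big(\frac{|x|^2}{4t}\Big),\\
I(\rho)=\int_0^1s^{A-1}(1-s)^{B-1}e^{i\rho s}ds .
\end{gather*}
By dominated convergence, $\Phi_{\mu^2-it}=e^{\mu^2\Delta}\overline{\Phi_{it}}$. The heat flow preserves positivity. So the first assertion follows once we find $A$ and $\varsigma$ with $\re(\overline\varsigma\,\Phi_{it})\ge0$ for all $t>0$. Our choices will also satisfy $\re\varsigma>0$.

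\emph{Case 1: $4\le n\le5+4k$.}
Here $a<2$. This is immediate from \eqref{crit} if $n\le4+4k$. If $n=5+4k$, then $\gamma=-4$ at $p=2$, so $p_k(n)<2$ and again $a<2$.

Take $A=1$, $B=\frac n2-1\ge1$ and $\varsigma=1$. Then $\re\Phi_{it}$ is a positive multiple of
\[
\int_0^1(1-s)^{B-1}\sin(\rho s)\,ds .
\]
This is the sine transform of a nonnegative nonincreasing function, so it is nonnegative.

\emph{Case 2: $n\le3$.}
Here $k=0$. We take $0<A<B\le1$ and $\overline\varsigma=e^{i\pi A/2}$, and show that $\re I\ge0$. This is clear for $0\le\rho\le1$.

For $\rho\ge1$, deform the segment $[0,1]$ into the two vertical rays above its endpoints. The ray above $1$ contributes at most $\Gamma(B)\rho^{-B}$ in absolute value. The ray above $0$ contributes
\[
e^{i\pi A/2}\int_0^\infty y^{A-1}(1-iy)^{B-1}e^{-\rho y}dy .
\]
Since $|(1-iy)^{B-1}-1|\le(1-B)y$, we get
\[
\rho^A\re I(\rho)\ge Q(A,B):=\Gamma(A)\Big(\cos\frac{\pi A}2-A(1-B)\Big)-\Gamma(B).
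\]
It suffices to choose $A$ with $2A>a$ and $Q(A,B)>0$.
\begin{itemize}
\item If $n=1$, then $p_0(1)<4$, so $a<\frac14$. Take $(A,B)=(\frac18,\frac38)$. Then $Q>7.5\cdot0.9-2.4>0$.
\item If $n=2$, then $a=2-\sqrt2<\frac23$. Take $(A,B)=(\frac13,\frac23)$. Then $Q>2.6\cdot0.75-1.4>0$.
\item If $n=3$, then $a=1$ and $Q(\frac12,1)=\sqrt{\pi/2}-1>0$. By continuity we may take $A$ slightly larger than $\frac12$, with $B=\frac32-A$.
\end{itemize}

Finally we prove the strict lower bound. By \eqref{kummer}, $\Phi_{\mu^2}(x)\sim(\mu+|x|)^{-2A}$. For $0\le t\le\mu^2$, the identity $\partial_\tau E_\tau=\Delta E_\tau$ together with \eqref{gauss} and \eqref{Phi} gives
\[
|\Phi_{\mu^2-it}(x)-\Phi_{\mu^2}(x)|\lesssim\frac t{\mu^2}\,\Phi_{\mu^2}(x/3)\lesssim\frac t{\mu^2}(\mu+|x|)^{-2A}.
\]
Since $\re\varsigma>0$, the second assertion follows for $t\le c\mu^2$ with $c$ small.
\end{proof}

\end{document}
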